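# Area-minimizing currents with real-analytic boundary have finite topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove White's conjecture that a two-dimensional area-minimizing integral current in Euclidean space, bounded by real-analytic curves, has finite topology and finitely many singular points. The codimension and the boundary multiplicity are arbitrary.

## 1. Introduction

Let $T$ be a two-dimensional area-minimizing integral current in $\mathbb R^{n+2}$ with $\partial T=q[\![\Gamma]\!]$. Away from $\Gamma$, it is a branched minimal surface with isolated singularities (Chang [Ch], De Lellis–Spadaro–Spolaor [DSS], building on Almgren [Alm]). This does not prevent singular points or handles from accumulating at $\Gamma$.

White [W2] excluded true boundary branch points for classical minimizers with real-analytic boundary. He conjectured that $T$ has finite topology whenever $\Gamma$ is real-analytic. See [DDHM] and [DZ] for discussions of the conjecture.

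### Previous results

- In codimension one, $T$ is regular at the boundary (Hardt–Simon [HS]).
- In any codimension, boundary points of density $q/2$ are regular (Allard [All] for $q=1$, De Lellis–Nardulli–Steinbrüchel [DNS2] for all $q$). This covers curves on the boundary of a uniformly convex set.
- Without convexity, the best result was that regular boundary points are open and dense in $\Gamma$. This is due to De Lellis–De Philippis–Hirsch–Massaccesi [DDHM] for $q=1$, to Nardulli–Resende [NR] for all $q$, and to Fleschler–Resende [FR] for all $q$ in all dimensions. It leaves room for a singular set of positive length.
- De Lellis–Zhao [DZ] proved the linearized conjecture, for multivalued Dirichlet minimizers with $q=1$.

For $C^\infty$ curves, the boundary singular set can have Hausdorff dimension one [DDHM]. In smooth Riemannian metrics the topology can be infinite [DDH].

### New results

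A *branched minimal disc* is the image of an injective conformal harmonic map of a disc that is an immersion away from the centre. As in [NR], a point of $\Gamma$ is *regular* if, near it, $\operatorname{spt}T$ either lies in one smooth embedded surface, or is a finite union of smooth half-discs that meet only along $\Gamma$, with distinct tangent half-planes.

**Theorem 1.** *Let $T$ be a two-dimensional area-minimizing integral current in an open subset of $\mathbb R^{n+2}$. Suppose $\partial T=q[\![\Gamma]\!]$, where $q\ge1$ and $\Gamma$ is a properly embedded real-analytic curve. Then each $x\in\Gamma$ has a neighbourhood in which*
$$T=\sum_{i=1}^q[\![\Sigma_i]\!]+\sum_{j=1}^J[\![\Delta_j]\!],$$
*without cancellation of mass. The $\Sigma_i$ are embedded minimal half-discs with boundary $\Gamma$, analytic up to $\Gamma$. The $\Delta_j$ are branched minimal discs centred at $x$. Repetitions and $J=0$ are allowed. In this neighbourhood $T$ has no singular point, interior or boundary, except possibly $x$.*

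**Theorem 2 (White's conjecture).** *Let $T$ be an area-minimizing integral current in $\mathbb R^{n+2}$ whose boundary is a finite sum of disjoint closed embedded real-analytic curves with positive integer multiplicities. Then $T$ has finitely many singular points. Moreover $T=f_\#[\![M]\!]$ and $\mathbf M(T)=\operatorname{Area}(f)$, where $M$ is a compact bordered Riemann surface and $f$ is conformal, harmonic, and an analytic immersion near $\partial M$.*

For an analytic Jordan curve of multiplicity one, it follows that the least area of spanning surfaces of genus $g$ equals $\mathbf M(T)$ for all large $g$. Every Federer–Fleming solution of the Plateau problem for such a curve is therefore a Douglas solution.

### Method

We start from the central idea of [NR] and [DDHM]. At a flat two-sided boundary point, one compares $T$ with a reference surface through $\Gamma$ and blows up the normal displacement. A well-chosen reference surface prevents the blow-up from being a single harmonic sheet. Those papers apply this at "collapsed" points, where a single sheet is the only possibility.

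We apply it at every flat point, using exact minimal surfaces through $\Gamma$ as references. If a blow-up is not a single sheet, a cycle splits off from $T$. If it is a single sheet, the reference surface can be improved. If the improvement never stops, we obtain a formal power series. The main new step is to prove that this series converges, using a frequency bound whose error stays below $1/2$ however large the frequency is.

We also borrow Weiss's form of monotonicity [We], White's Fourier comparison on slices [W1], and the analysis of homogeneous maps in [DZ]. Frequency relative to a fixed minimal surface was used in the interior by Brena–Decio [BD].

## 2. Reduction to flat points

Besides standard facts from [Fe] and [Si], we use three results about two-dimensional minimizers.

**(I) Interior structure** ([Ch], [DSS]). Near an interior point of its support, $T$ is a finite sum of branched minimal discs centred there. Any two coincide or meet only at the centre.

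**(II) Tangent cones** ([DNS1, Theorem 2.1 and Proposition 4.1], extending Hirsch–Marini [HM]). At $x\in\Gamma$ the tangent cone is unique. The mass ratios, and the rescaled supports in Hausdorff distance, converge at a power rate. The cone is a sum of two cones whose supports meet at most at $0$. The first is a possibly empty sum of planes. The second is either a sum of $q$ half-planes, or a *flat cone* $Q^+[\![V^+]\!]+Q^-[\![V^-]\!]$. Here $V^\pm$ are the halves of an oriented plane, $Q^-\ge1$, and $Q^+-Q^-=q$.

**(III) One-sided points** ([DNS2, Theorem 1.2]). If the density at $x\in\Gamma$ is $q/2$, then near $x$ the current is a sum of $q$ smooth half-discs. Any two coincide, or meet only along $\Gamma$ with distinct tangent half-planes. For analytic $\Gamma$ they extend analytically across $\Gamma$ by [Mo].

Say that $T$ *splits* at $x$ if, near $x$, we have $T=T_0+T_1$ with $\partial T_1=0$ and $\operatorname{spt}T_0\cap\operatorname{spt}T_1=\{x\}$. Summands of a minimizer whose masses add are minimizers. So $T_0$ is then minimizing, and its density at $x$ is smaller than that of $T$ by at least one.

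**Proposition 3.** *In the setting of Theorem 1, suppose the tangent cone at $x$ is flat. Then either $T$ splits at $x$, or near $x$ its support lies in an embedded analytic minimal surface.*

Sections 3–7 prove this proposition. We first deduce the theorems.

*Proof of Theorem 1.* We obtain the decomposition by induction on the density. If the first cone in (II) is nonzero, Hausdorff convergence separates the punctured support into two relatively closed parts. Then $T$ splits, because a flat 1-chain supported at a point is zero. Otherwise (III) or Proposition 3 applies. If $\operatorname{spt}T$ lies in a surface $S$, the constancy theorem gives $T=q[\![S^+]\!]+Q^-[\![S]\!]$.

Thus $T$ is the sum of a minimizing cycle and of a current $\sum_i[\![\Sigma_i]\!]$ that is regular at $x$. Apply (I) to the cycle.

Let $S_i$ be the analytic extension of $\Sigma_i$. We claim that near $x$ either $\Delta_j\cap\Sigma_i=\{x\}$ or $\Delta_j=S_i$. The preimage of $\Sigma_i$ in the parameter disc of $\Delta_j$ is semianalytic. So if $x$ is not isolated in the intersection, the intersection contains an arc lying in $\Sigma_i\setminus\Gamma$ or in $\Gamma$.

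In the first case the two surfaces agree on an open set, since interior singularities are isolated. In the second case the arc locally cuts $\Delta_j$ in two, and one half together with $\Sigma_i$ forms a minimizing cycle. By (I), this cycle is an analytic surface near some point of the arc, so again $\Delta_j$ and $S_i$ agree on an open set. Analyticity proves the claim.

If $\Delta_j=S_i$ for one $i$, then $\Delta_j\supset\Gamma$, so the same holds for all $i$. Hence every point near $x$, other than $x$, is regular. ∎

*Proof of Theorem 2.* The support is compact, so Theorem 1 and (I) show that the singular set is finite.

Let $\widehat M$ be the set of distinct oriented pointed germs occurring in these local descriptions, with each $\Sigma_i$ represented by the germ of $S_i$. The local descriptions give charts that make $\widehat M$ a compact bordered Riemann surface, and its projection to $\mathbb R^{n+2}$ is conformal and harmonic.

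The germs $S_i$ at boundary points form finitely many disjoint closed curves in $\widehat M$. These include $\partial\widehat M$ and contain no branch point. The multiplicity of $T$ lifts to a function that is locally constant off these curves. Take $M$ to be the disjoint union, over $l\ge1$, of the closures of the sets where this function is at least $l$. ∎

## 3. Minimal surfaces through $\Gamma$

Write $\mathbb R^{n+2}=\mathbb C\times\mathbb R^n$. Take $x=0$, let $V^\pm$ be the upper and lower half-planes of $\mathbb C$, and put $m=Q^++Q^-$. By (II) there is $\alpha\in(0,1)$ such that, near $0$,
$$\operatorname{dist}(X,\mathbb C)=O(|X|^{1+\alpha})\ \text{ on }\operatorname{spt}T,\qquad \|T\|(B_r)=\tfrac m2\pi r^2+O(r^{2+\alpha}).\tag{3.1}$$

In Sections 3–6, the constants $C$ (large) and $c_0$ (small) depend only on $n$ and $m$. So do implied constants, except in asymptotic statements at the origin. We fix $\varepsilon>0$ small in terms of $n$ and $m$.

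### Björling surfaces

Let $\gamma$ parametrize $\Gamma$ by arclength, with $\gamma(0)=0$. Choose an analytic orthonormal frame $f_1=\gamma',f_2,\dots,f_{n+2}$ along $\gamma$ that is the standard basis at $0$. Extend these maps holomorphically. For a convergent power series $p$ with coefficients in $\mathbb R^n$ and $p(0)=0$, set
$$\nu_p=\sqrt{1-p\cdot p}\,f_2+\sum_{a=1}^np^af_{a+2},\qquad Y_p(z)=\operatorname{Re}\gamma(z)+\operatorname{Im}\int_0^z\nu_p .$$
Since $(\gamma'-i\nu_p)\cdot(\gamma'-i\nu_p)=0$, the map $Y_p$ is conformal and harmonic. It equals $\gamma$ on the real axis. Its image $S_p$ is a minimal surface containing $\Gamma$ near $0$. Define
$$\operatorname{ord}p=\sup\{\kappa:\ \operatorname{dist}(X,S_p)=O(|X|^\kappa)\text{ as }X\to0\text{ in }\operatorname{spt}T\}\in[1+\alpha,\infty].$$

We use the submultiplicative norms $\|\sum a_jz^j\|_R=\sum(1+j)^3|a_j|R^j$. Working *at scale $R$* means dilating space by $1/R$. This replaces $p(z)$ and $f_i(z)$ by $p(Rz)$ and $f_i(Rz)$. Choose $R_*$ so that at every scale $R\le R_*$:

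- $T$ is minimizing in $B_3$, and $\|T\|(B_s)\le m\pi s^2$ for $s\le3$;
- $\operatorname{dist}(X,\mathbb C)\le\varepsilon|X|$ on $\operatorname{spt}T\cap B_3$;
- $\Gamma\cap B_3\subset\gamma((-4,4))$, and $\|f_i-f_i(0)\|_4\le\varepsilon$.

Call $(p,R)$ *admissible* if $R\le R_*$ and $\|p\|_R\le\varepsilon$.

### Normal coordinates

Fix an admissible pair and work at scale $R$. On the closed unit disc $\overline{\mathbb D}$, the map $Y=Y_p$ is $C\varepsilon$-close in $C^4$ to the inclusion. Let $\lambda$ be its conformal factor and $\vec S(z)$ its unit tangent 2-vector.

Parallel transport along rays from $0$ gives an orthonormal normal frame $n_a(z)$, which we use to identify normal vectors with elements of $\mathbb R^n$. The map
$$\Psi(z,v)=Y(z)+\sum_a v^an_a(z)$$
is $C\varepsilon$-close in $C^2$ to the identity on $\mathbb D\times B_1^n$. We call its image the *tube*, and use $z=\rho e^{i\theta}$ and $v$ as coordinates there.

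In the tube, $\Gamma=\{v=0,\ z\in\mathbb R\}$, and $|v|\le C\varepsilon\rho$ on $\operatorname{spt}T$. The constancy theorem and the form of the tangent cone give
$$z_\#T=Q^+[\![\mathbb D^+]\!]+Q^-[\![\mathbb D^-]\!].\tag{3.2}$$
Let $Q$ be the function equal to $Q^\pm$ on $\mathbb D^\pm$.

The tangential part of $d\Psi$ is $(I-A_v)dY$, where the shape operator $A_v$ is trace-free and $|A_v|\le C\varepsilon|v|$. The normal part is
$$\nabla v=dv+\omega v\,d\theta,\qquad \omega_{ab}=n_a\cdot\partial_\theta n_b.$$
Since $\partial_\rho\omega_{ab}=\partial_\rho n_a\cdot\partial_\theta n_b-\partial_\theta n_a\cdot\partial_\rho n_b$, we have
$$|\partial_\rho\omega|\le\varepsilon\rho,\qquad|\omega|\le\varepsilon\rho^2,\qquad|\partial_\theta\omega|\le C.\tag{3.3}$$

Let $dA=\rho\,d\rho\wedge d\theta$. Then $\lambda^2dA(\vec T)=\langle\vec T,\vec S\rangle/\det(I-A_v)$. As $A_v$ is trace-free,
$$\big|\,2-2\lambda^2dA(\vec T)-|\vec T-\vec S|^2\big|\le\varepsilon|v|^2.\tag{3.4}$$

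**Lemma 4.** *If $\tilde p-p=jb\,z^{j-1}+O(z^j)$ with $b\ne0$, then*
$$Y_{\tilde p}-Y_p=b\operatorname{Im}z^j+O(|z|^{j+1}).$$
*Consequently $\operatorname{ord}\tilde p\ge\min(\operatorname{ord}p,j)$ and $\min(\operatorname{ord}p,\operatorname{ord}\tilde p)\le j$.*

*Proof.* The expansion and the first inequality follow from the definitions. By (3.2), $\operatorname{spt}T$ has points over $z=se^{i\pi/(2j)}$ for all small $s$. Near these points the two surfaces are at distance comparable to $s^j$, since $b$ is normal at $0$. This gives the second inequality. ∎

**Lemma 5.** *If $X\in\operatorname{spt}T$ and $B_s(X)$ lies in the tube, then $|v(X)|^2\le Cs^{-2}\int_{B_s(X)}|v|^2\,d\|T\|$.*

*Proof.* Let $u=|v|^2/2$. If $\pm k$ are the eigenvalues of $A_v$, then those of $D^2u$ are $-k/(1-k)$, $k/(1+k)$ and $1$. Hence $\operatorname{tr}_TD^2u\ge-Cu$.

The first variation of $T$ vanishes on vector fields that vanish on $\Gamma$, and both $u$ and $Du$ vanish there. The usual monotonicity computation therefore gives
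$$\frac d{ds}\Big(s^{-2}\!\int_{B_s(X)}\!u\Big)\ge\frac1{2s^3}\int_{B_s(X)}(s^2-|\cdot-X|^2)\operatorname{tr}_TD^2u\ge-\frac Cs\int_{B_s(X)}u .$$
Integrate, using that the density is at least one off $\Gamma$. ∎

## 4. Slices and competitors

A dot denotes $d/dt$, where $t=\log r$. Functions are integrated against $\|T\|$ and forms against $T$, unless another measure is shown. For $0<r\le1$ put
$$E=\int_{\rho<r}|\vec T-\vec S|^2,\qquad L=\int_{\rho<r}|v|^2,\qquad F=E-\varepsilon L,\qquad h=\int_{\rho<r}d|v|^2\wedge d\theta,$$
$$\eta=r^{-1}\sup_{\operatorname{spt}T\cap\{\rho\le r\}}|v|,\qquad e=\dot E/r^2 .$$
By (3.2) and (3.4),
$$F\le2\Big(\|T\|(\{\rho<r\})-\int_{\mathbb D_r}Q\lambda^2\,dA\Big).\tag{4.1}$$

The tangential gradient of $\rho$ is nonzero $\|T\|$-almost everywhere. Otherwise, by analyticity, $\rho$ would be constant on a component of the interior regular set in the tube. By (I), taking the closure of that component adds only countably many points. The component would then carry a compactly supported cycle whose removal lowers the mass.

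By the coarea formula, $E$, $L$ and $h$ are therefore locally absolutely continuous. For almost every $r$, let $T_r$ be the slice of $T$ at $\rho=r$. Stokes' theorem gives $h=T_r(|v|^2d\theta)$.

Write $\vec S=\tau_1\wedge\tau_2$, with $\tau_1,\tau_2$ orthonormal and $\tau_1=D\rho/|D\rho|$. Write $\vec T=\xi_1\wedge\xi_2$, with $\xi_1,\xi_2$ orthonormal and $\xi_2$ orienting the slice. Then
$$\xi_1=a\tau_1+b\tau_2+\zeta_1,\qquad\xi_2=c\tau_2+\zeta_2,$$
where $a>0$ and $\zeta_1,\zeta_2$ are normal to $\vec S$. We have
$$|\vec T-\vec S|^2=2(1-ac),\qquad b^2+|\zeta_2|^2\le2(1-ac),\qquad|a-c|\le1-ac.\tag{4.2}$$
Moreover,
$$k:=d\theta(\tau_2)=\frac{1+O(|v|)}{\lambda r},\qquad d\theta(\tau_1)=O(|v|/r),\qquad|D\rho|=\frac{1+O(|v|)}\lambda .$$

On the slice we use the length element $d\sigma=k\,d\|T_r\|$, so that $d\theta=c\,d\sigma$ and $\nabla_\sigma v=\zeta_2/k$. The coarea formula reads
$$\frac d{dt}\int_{\rho<r}\phi=\int\phi\,\frac{\mathcal J}a\,d\sigma,\qquad\mathcal J=\frac r{k|D\rho|}=\lambda^2r^2(1+O(|v|)).$$
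With norms and inner products in $L^2(d\sigma)$, set
$$H=\|v\|^2,\qquad P=\|\nabla_\sigma v\|^2,\qquad w=\lambda r\zeta_1.$$
The vector $w$ plays the role of $r\partial_rv$.

**Lemma 6.** *For almost every $r$,*
$$\int(1-c)\,d\sigma\le Ce,\qquad\int d\sigma\le m\pi+Ce,\qquad\|w\|^2+P\le(1+C\eta)\dot E,\tag{4.3}$$
$$0\le H-h\le C\eta^2\dot E,\qquad H\le C\eta^2(r^2+\dot E),\qquad\dot L\le Cr^2(H+\eta^2\dot E),\tag{4.4}$$
$$|\dot h-2\langle v,w\rangle|\le C\eta(\dot E+H),\tag{4.5}$$
$$L\le2r^2h+Cr^2E.\tag{4.6}$$
*More generally, for a bounded Borel map $B$ with values in $\mathbb R^n$,*
$$\Big|\frac d{dt}\int_{\rho<r}B\cdot dv\wedge d\theta-\langle B,w\rangle\Big|\le\frac Cr\,(\dot E+H)\sup_{\operatorname{spt}T_r}|B|.\tag{4.7}$$

*Proof.* We have
$$\dot E=\int\big[2(a^{-1}-1)+2(1-c)\big]\mathcal J\,d\sigma.$$
The two terms in brackets dominate $|\zeta_1|^2$ and $|\zeta_2|^2$ respectively. Also $\int c\,d\sigma=m\pi$ by (3.2). This gives (4.3), and (4.4) follows using $|v|\le\eta r$.

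Since $dv\wedge d\theta=\nabla v\wedge d\theta$, the derivative in (4.7) equals
$$\int B\cdot\big[ck\,\zeta_1-(bk+a\,d\theta(\tau_1))\zeta_2\big]\frac{\mathcal J}a\,d\sigma .$$
The integrand differs from $B\cdot w$ by at most
$$C|B|\Big(r\,\frac{|a-c|+|b||\zeta_2|}a+r|v|(|\zeta_1|+|\zeta_2|)\Big).$$
Now (4.2) and (4.3) give (4.7). Taking $B=2v$ gives (4.5).

Finally, $dA(\vec T)\ge\frac12-C|\vec T-\vec S|^2$. Stokes' theorem for $|v|^2\rho^2d\theta$ gives
$$r^2h=\int_{\rho<r}\big(2|v|^2dA+\rho^2\,d|v|^2\wedge d\theta\big)\ge L-Cr^2E-Cr\sqrt{LE},$$
which implies (4.6). ∎

### Profiles and fillings

A *profile* $g$ is a finite family of $H^1$ maps $g_i(\theta)$ into $\mathbb R^n$, consisting of:

- exactly $q$ *arcs*, defined on $[0,\Theta_i]$ and zero at both ends, where $\Theta_i$ is a positive odd multiple of $\pi$;
- possibly some *loops*, defined on $\mathbb R/\Theta_i\mathbb Z$, where $\Theta_i$ is a positive even multiple of $\pi$.

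We require $\sum\Theta_i=m\pi$. A profile thus covers the upper and lower half-circles $Q^+$ and $Q^-$ times. Its *graph* is the sum of the oriented graphs of the $g_i$ in $(\mathbb R/2\pi\mathbb Z)\times\mathbb R^n$. Integrals in $\theta$, and squared norms of profiles, are summed over $i$.

A *filling* of a Lipschitz profile $g$ at radius $r$ is a family of profiles $G(s,\theta)$, $0\le s\le r$, Lipschitz in $(s,\theta)$, with $G(r,\cdot)=g$ and each $G_i(0,\cdot)$ constant. At one intermediate radius we allow a switch to another profile with the same graph. Set
$$\mathcal D(G)=\int_0^r\!\!\int\big(|\partial_sG|^2+s^{-2}|\partial_\theta G+\omega G|^2+\varepsilon|G|^2\big)\,d\theta\,s\,ds .$$

**Lemma 7.** *For almost every $r$ with $e\le c_0$ there is a Lipschitz profile $g$ such that*
$$H-C\eta\dot E\le\|g\|^2\le H,\qquad\|g'+\omega(r,\cdot)g\|^2\le P+C(\eta+e)\dot E,\tag{4.8}$$
$$\Big|T_r(\phi(\theta,v)d\theta)-\int\phi(\theta,g)\,d\theta\Big|\le Ce\sup(|\phi|+|\partial_\theta\phi|)\quad\text{for all }\phi\in C^1,\tag{4.9}$$
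*and every filling $G$ of $g$ satisfies*
$$F\le\mathcal D(G)+C\sqrt e\,(\dot E+H).\tag{4.10}$$

*Proof.* By [Fe, 4.2.25], $T_r$ decomposes without cancellation into $q$ curves from $\gamma(r)$ to $\gamma(-r)$ and countably many closed curves. Let $l_i$ be the $\sigma$-length of the $i$th curve, and let $\Theta_i$ be the integral of $d\theta$ along it. Then $l_i\ge|\Theta_i|$ and $\sum(l_i-\Theta_i)\le Ce$. So no $\Theta_i$ is negative. The curves with $\Theta_i=0$ have total length at most $Cre$, and they bound cones of total area at most $Cr^2e^2$.

Parametrize each remaining curve as $(\theta(\sigma),v(\sigma))$, $0\le\sigma\le l_i$. Define
$$\bar\theta(\sigma)=\theta(0)+\sigma\Theta_i/l_i,\qquad g_i(\bar\theta(\sigma))=v(\sigma).$$
Then $|\theta-\bar\theta|\le Ce$ and $1\le l_i/\Theta_i\le1+Ce$. This gives (4.9) and the first part of (4.8). The second part follows from
$$g_i'+\omega(r,\bar\theta)g_i=\frac{l_i}{\Theta_i}\nabla_\sigma v+O(e+1-c)|v|.$$

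Interpolate linearly between $\theta$ and $\bar\theta$, keeping $r$ and $v$ fixed. This homotopy has area at most
$$Cre\int|\partial_\sigma v|\,d\sigma\le Cre\sqrt{P+H}\le C\sqrt e\,(\dot E+H).$$

The area of the map $se^{i\theta}\mapsto\Psi(se^{i\theta},G(s,\theta))$ is at most half its Dirichlet integral. Because $A_G$ is trace-free, this is at most $\int_{\mathbb D_r}Q\lambda^2dA+\frac12\mathcal D(G)$. This surface, the homotopy and the cones together have the same boundary as the part of $T$ in $\{\rho<r\}$. Retract them onto $\overline B_2$ if necessary. Minimality and (4.1) give (4.10). ∎

## 5. A frequency bound uniform in the order

We say that an admissible pair $(p,R)$ satisfies $(\mathrm H_K)$ if $\operatorname{ord}p\ge K$ and, at scale $R$,
$$|v|\le K^{-5}\rho^2\ \text{ on }\operatorname{spt}T\text{ in the tube},\qquad E(1)\le K^{-5}.$$

**Proposition 8.** *There is $K_0=K_0(n,m)$ such that $(\mathrm H_K)$ with $K\ge K_0$ implies*
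$$E(r)\ge(K-\tfrac12)h(r)\qquad(0<r<1),\tag{5.1}$$
$$r\eta(r)+E(r)^{1/2}\le K^{-22}r^2\qquad(0<r\le1-K^{-1/2}).\tag{5.2}$$

*Proof.* **Step 1: comparison.** Suppose $e\le c_0$ and $\kappa\ge1$. Use the filling $G=(s/r)^\kappa g$. By (3.3), $|\omega(s,\theta)-\omega(r,\theta)|\le\varepsilon r(r-s)$. Also
$$\int_0^r(s/r)^{2\kappa}\frac{ds}s=\frac1{2\kappa},\qquad\int_0^r(s/r)^{2\kappa}(r-s)\frac{ds}s=\frac r{2\kappa(2\kappa+1)}.$$
Writing $\nabla g=g'+\omega(r,\cdot)g$, we get
$$2\kappa\mathcal D(G)\le\kappa^2\|g\|^2+\|\nabla g\|^2+C\varepsilon r^2\big(\|g\|^2+\kappa^{-1}\|g\|\|\nabla g\|\big).$$
Lemma 7 then gives
$$2\kappa F\le\kappa^2H+P+C\varepsilon r^2(H+\kappa^{-2}\dot E)+C\kappa(\eta+\sqrt e)(\dot E+H).\tag{5.3}$$

**Step 2: proof of (5.1).** Put $\kappa(r)=K-(1+r)/4$ and $W=F-\kappa h$. Then
$$\dot W=\dot E-\varepsilon\dot L-\kappa\dot h+rh/4.$$
We claim that $\dot W\ge2\kappa W$ almost everywhere on $\{W<0\}$. Recall that $\eta\le K^{-5}r$.

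If $\dot E>100K^2H$, Lemma 6 gives $\kappa|\dot h|\le\dot E/3$ for large $K$. It follows that $\dot W\ge\dot E/2\ge0$.

If $\dot E\le100K^2H$, then (4.4) gives $e\le CK^2\eta^2(1+e)$, so $\sqrt e\le CK\eta$. Lemma 6 and (5.3) yield
$$\begin{aligned}\dot W-2\kappa W&\ge\|w-\kappa v\|^2+(P+\kappa^2H-2\kappa F)+\big(\tfrac r4-C\varepsilon r^2-CK^4\eta\big)H\\&\ge\big(\tfrac r4-C\varepsilon r^2-CK^4\eta\big)H\ \ge\ 0.\end{aligned}$$
This proves the claim.

If $W(r_1)<0$, integrating towards $0$ gives $W(r)\le W(r_1)(r/r_1)^{2K-1/2}$ for all $r<r_1$. On the other hand, $E\le Cr^2$, so $e$ is bounded along some sequence $r\to0$. Along that sequence $\operatorname{ord}p\ge K$ gives
$$-W\le\varepsilon L+KH=O(r^{2K-1/4}),$$
a contradiction. Hence $\kappa h\le F\le E$, and (5.1) follows.

**Step 3: proof of (5.2).** By (4.6) we now have $L\le Cr^2E$, so $F\ge E/2$. If $e\le K^{-3}$, then (5.3) and (4.4) give
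$$2\kappa F\le(\kappa^2+1)h+C\dot E\le(\kappa+1)F+C\dot E,$$
so $\dot E\ge c_0KE$. If $e>K^{-3}$, the same conclusion holds as long as $E\le K^{-4}r^2$.

Thus $E/r^2$ is nondecreasing wherever it is below $K^{-4}$. Starting from $E(1)\le K^{-5}$ and decreasing $r$, we conclude that $\dot E\ge c_0KE$ almost everywhere. Hence $E(r)\le r^{c_0K}$.

Lemma 5, on balls of radius $\rho/(2K)$, now gives $|v|^2\le CK^2\rho^{c_0K}$ for $\rho\le1-K^{-1/2}$. Since $(1-K^{-1/2})^{c_0K-4}$ decays faster than any power of $K$, (5.2) follows. ∎

## 6. Unbounded order implies regularity

Proposition 8 says that a surface of order at least $K$ sees $T$ with frequency at least $K-\frac12$. The next lemma says that a change of Björling data of degree at most $K-2$ has frequency below $K-\frac12$.

**Lemma 9.** *Let $(p,R)$ and $(p',R)$ be admissible, and let $K=2k$ with $k\ge2$. Suppose that at scale $R$*
$$p'-p=\sum_{j=k}^{K-1}jb_jz^{j-1}.$$
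*Put $U=Y_{p'}-Y_p$. Let $\Pi'(z)$ be the normal projection of $S_{p'}$ at $Y_{p'}(z)$, and put $\chi=|\Pi'DU|+\sqrt\varepsilon\,|U|$. Then for $0<r\le1$,*
$$\int_{\mathbb D_r}Q\chi^2\,dA\le(K-\tfrac12)\int_{|z|=r}Q|\Pi'U|^2\,d\theta-\frac12\sum_j|b_j|^2r^{2j}.$$

*Proof.* By rescaling we may take $r=1$. It suffices to prove the inequality on each half-disc, without the factor $Q$.

The formula for $\nu_p$ gives $\nu_{p'}-\nu_p=M(z)(p'-p)$. Here $M=\sum M_lz^l$ has real matrix coefficients, $M_0$ is the inclusion of $\mathbb R^n$, and $\|M-M_0\|_1\le C\varepsilon$. Therefore
$$U=\sum_{j\ge k}u_j\rho^j\sin j\theta,\qquad u_j=b_j+\sum_{l\ge1}\frac{j-l}jM_lb_{j-l}.$$

For functions on the unit circle define
$$[f]^2=\sum_{j\in\mathbb Z}d_j|\hat f_j|^2,\qquad d_j=\big|K-\tfrac12-|j|\big|.$$
Since $d_j\ge\frac12$, we have $d_{j+l}\le(1+2|l|)d_j$. So shifting Fourier coefficients by $l$ has norm at most $(1+2|l|)^{1/2}$. Put
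$$U_0=\sum b_j\sin j\theta,\qquad N^2=\sum(K-\tfrac12-j)|b_j|^2\ge\tfrac12\sum|b_j|^2.$$
The shift bound gives $[U-U_0]\le C\varepsilon N$, and hence $[U]\le CN$. As $U$ has only modes $j\ge k$, and $j\le CKd_j$,
$$\int_{\mathbb D}|U|^2\,dA\le CN^2/K,\qquad\int_{\mathbb D}|DU|^2\,dA\le CKN^2.\tag{6.1}$$

Fix a half-circle $I$. Let $\widetilde\Pi$ be the extension of $\Pi'|_I$ that is even in $\theta$. It is continuous and piecewise $C^2$, so the Fourier coefficients of $\widetilde\Pi-\Pi'(0)$ are bounded by $C\varepsilon(1+|l|)^{-2}$. The shift bound gives $[\widetilde\Pi U-U_0]\le C\varepsilon N$.

Let $\mathcal L$ be the Fourier multiplier $K-\frac12-|j|$. Then $|\int f\cdot\mathcal Lg\,d\theta|\le2\pi[f][g]$. Since $U$ is odd in $\theta$,
$$\int_I\Pi'U\cdot\big((K-\tfrac12)U-\partial_\rho U\big)\,d\theta=\frac12\int_0^{2\pi}\widetilde\Pi U\cdot\mathcal LU\,d\theta\ge\Big(\frac\pi2-C\varepsilon\Big)N^2.$$

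Finally, $U$ is harmonic and vanishes on the real axis, and $|D\Pi'|\le C\varepsilon$. Integrating by parts on the corresponding half-disc and using (6.1),
$$\int_{\mathbb D^\pm}\chi^2\,dA\le\int_I\Pi'U\cdot\partial_\rho U\,d\theta+C\sqrt\varepsilon\,N^2.$$
The last two inequalities prove the lemma. ∎

**Proposition 10.** *Suppose that for every $K$ there is a polynomial $p$ with $\operatorname{ord}p\ge K$. Then there is a convergent series $p_\infty$ such that $\operatorname{spt}T\subset S_{p_\infty}$ near $0$.*

*Proof.* Fix a large integer $k_0$ and put $k_i=2^ik_0$. By Lemma 4 we may truncate to obtain polynomials $p_i$ with
$$\deg p_i\le k_i-2,\qquad\operatorname{ord}p_i\ge k_i.$$
The same lemma shows that $p_{i+1}-p_i$ is divisible by $z^{k_i-1}$.

Choose $R_0\le R_*$ so small that $\|p_0\|_{R_0}\le\varepsilon/2$ and $(p_0,R_0)$ satisfies $(\mathrm H_{k_0})$. This is possible by $\operatorname{ord}p_0>2$, (3.1) and (4.1). Put $R_{i+1}=(1-2k_i^{-1/2})R_i$. These radii decrease to some $R_\infty>0$.

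We prove by induction that
$$\|p_{i+1}-p_i\|_{R_{i+1}}\le k_i^{-11},\qquad(p_{i+1},R_{i+1})\text{ satisfies }(\mathrm H_{k_{i+1}}).\tag{6.2}$$
We take $k_0$ so large that $\sum k_i^{-11}\le\varepsilon/2$. This makes all the pairs below admissible.

Write $k=k_i$, $K=2k$, $\beta=k^{-11}$, $p=p_i$ and $p'=p_{i+1}$. Primes will mark quantities defined using $p'$. Let $R$ be the largest number in $(0,R_{i+1}]$ with $\|p'-p\|_R\le\beta$, and work at scale $R$. Then $\|U\|_{C^2(\mathbb D)}\le C\beta$ and $|U(z)|\le C\beta|z|^2$.

The coordinates for $p$ remain defined on the larger tube coming from scale $R_i$. Rescaling (5.2) gives
$$|v|\le\beta^2\rho^2\ \text{ on }\operatorname{spt}T\cap\{\rho\le1+k^{-1/2}\},\qquad E(1+k^{-1/2})\le C\beta^4.\tag{6.3}$$

**Step 1: $(p',R)$ satisfies $(\mathrm H_K)$.** Let $X=Y'(z')+N'$ be a point of $\operatorname{spt}T$ in the primed tube, with $N'$ normal to $S_{p'}$. Replace $Y'(z')$ by $Y(z')$, and $N'$ by its component normal to $S_p$ there. This moves the point by at most $C\beta$. Hence $X=Y(z)+N$, with $N$ normal to $S_p$ and $|z-z'|\le C\beta$. In particular (6.3) applies to $X$. We have
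$$Y(z)-Y(z')=U(z')+N'-N.$$

Projecting onto the tangent plane of $S_{p'}$ gives $|z-z'|\le C(|U(z')|+|N|)$. It follows that $|z|\le2|z'|$ and $|N'|\le C\beta|z'|^2$. Projecting onto the normal space, and using $\Pi'DY=-\Pi'DU$, gives
$$N'=-\Pi'U(z')+O(\beta^2).\tag{6.4}$$

Next, $|\vec S(z')-\vec S'(z')|=|\Pi'DU|/\lambda'+O(\beta^2)$, and $\vec S$ is $C\varepsilon$-Lipschitz. Thus
$$|\vec T-\vec S'(z')|\le|\vec T-\vec S(z)|+\chi(z')/\lambda'(z')+C\beta^2 .$$
Since $\chi\le C\beta$, this and (6.3) give $E'(1)\le C\beta^2$. So $(\mathrm H_K)$ holds when $k_0$ is large.

Squaring the last inequality, and using (3.2) and (3.4) for $p'$, also gives
$$E'(r)\le\int_{\mathbb D_r}Q\chi^2\,dA+C\beta^3.\tag{6.5}$$

**Step 2: $R=R_{i+1}$.** Suppose not. Then $\beta=\sum j^4|b_j|$ in the notation of Lemma 9, so $\sum|b_j|^2\ge K^{-9}\beta^2$.

Since $E'(1)\le C\beta^2$, we can choose $r\in(1-1/K,1)$ with $e'(r)\le1$ at which Lemma 6 holds. By (4.3), (6.4) and (3.2),
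$$h'(r)=\int_{|z|=r}Q|\Pi'U|^2\,d\theta+O(\beta^3).$$
Combining this with (6.5) and Lemma 9,
$$E'(r)-(K-\tfrac12)h'(r)\le-c_0K^{-9}\beta^2+CK\beta^3<0$$
for large $k_0$. This contradicts (5.1) for $(p',R)$, and (6.2) is proved.

By (6.2), the $p_i$ converge in $\|\cdot\|_{R_\infty}$ to a series $p_\infty$. So $Y_{p_i}\to Y_{p_\infty}$ uniformly on $\mathbb D_{R_\infty}$. By $(\mathrm H_{k_i})$, each point of $\operatorname{spt}T\cap B_{R_\infty/2}$ lies within $k_i^{-5}R_i$ of $Y_{p_i}(\mathbb D_{3R_\infty/4})$. Let $i\to\infty$. ∎

## 7. Finite order

**Proposition 11.** *Let $p$ be a polynomial with $\kappa=\operatorname{ord}p<\infty$. Then either $T$ splits at $0$, or $\kappa$ is an integer and some polynomial has order greater than $\kappa$.*

Fix an admissible scale. In this section constants may depend on $T$ and $p$, and $r$ is small. By (3.1) and (4.1), $\eta\le Cr^\alpha$ and $E\le Cr^{2+\alpha}$. The *dyadic integral* of a function at $r$ is its integral over $[r/2,r]$ with respect to $dt$.

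### Step 1: a spectral inequality

Put $\mathcal R=r^{\alpha/4}(\dot E+E+H)$. Lemma 6 gives
$$F=E+O(\mathcal R),\quad h=H+O(\mathcal R),\quad\dot h=2\langle v,w\rangle+O(\mathcal R),\quad\dot F\ge\|w\|^2+P-C\mathcal R.\tag{7.1}$$

On profiles let $\Lambda=(-\partial_\theta^2)^{1/2}$, with Dirichlet conditions on arcs. Its spectrum lies in the discrete set
$$\mathcal N=\{j/l:\ j,l\in\mathbb Z,\ j\ge0,\ 1\le l\le m\}.$$
Let $\operatorname{Dir}(G)$ be $\mathcal D(G)$ with $\omega$ and $\varepsilon$ replaced by zero. By (3.3),
$$\mathcal D(G)\le(1+r)\operatorname{Dir}(G)+Cr^2\sup_s\|G(s,\cdot)\|^2.\tag{7.2}$$

The harmonic extension $G=(s/r)^\Lambda g$ has $\operatorname{Dir}(G)=\langle\Lambda g,g\rangle$. It may be used in (4.10), because it is an $H^1$ limit of fillings. To see this, keep finitely many modes, make their radial factors Lipschitz near $0$, and extend the remainder with degree one.

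Call $r$ *good* if $\dot E\le r^{-\alpha/2}(E+H)$. At a good radius, (4.4) gives $e\le Cr^{\alpha/2}$. Lemma 7 then provides a profile with
$$\|g\|^2=H+O(\mathcal R),\qquad\|\Lambda g\|^2\le P+C\mathcal R,\qquad F\le\langle\Lambda g,g\rangle+C\mathcal R.\tag{7.3}$$

Fix $\mu,\mu'>0$ with no point of $\mathcal N$ strictly between them. Then $(\Lambda-\mu)(\Lambda-\mu')\ge0$, so
$$P+\mu\mu'H\ge(\mu+\mu')F-C\mathcal R.\tag{7.4}$$
This also holds at radii that are not good, since there $F\le E\le\mathcal R$.

### Step 2: decay rates

Take $\mu=\mu'=8\kappa$ in (7.4). With Lemma 6, this gives $8\kappa E\le4\dot E+C\eta^2r^2$. Hence $\dot E\ge2\kappa E-C_{\kappa'}r^{2\kappa'}$ for every $\kappa'<\kappa$. Integrating from $r$ to a fixed radius gives $E=O(r^{2\kappa'})$.

The definition of $h$ and the Cauchy–Schwarz inequality on dyadic annuli then give $h=O(r^{2\kappa'})$. We also have $L=O(r^{2\kappa+1})$. By (4.4), the dyadic integral of $\dot E+E+H$ is $O(r^{2\kappa'})$. So that of $\mathcal R$ is $O(r^{2\kappa+\alpha/5})$.

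Choose $0<\delta<\alpha/5$ so that $(\kappa-\delta,\kappa+\delta)$ contains no point of $\mathcal N\setminus\{\kappa\}$. Put $W=F-\kappa h$. By (7.1), and by (7.4) with $\mu=\kappa$ and $\mu'=\kappa\pm\delta$,
$$\begin{aligned}\dot W&\ge\|w-\kappa v\|^2+P-\kappa^2h-C\mathcal R\\&\ge\|w-\kappa v\|^2+(2\kappa\pm\delta)W-C\mathcal R.\end{aligned}\tag{7.5}$$

With the upper sign, integrate the derivative of $r^{-2\kappa-\delta}W$ from $r$ to a fixed radius. This gives $W\le Cr^{2\kappa+\delta}$. With the lower sign, integrate the derivative of $r^{-2\kappa+\delta}W$ from $0$, where this function tends to zero. Together these give
$$|W|\le Cr^{2\kappa+\delta},\qquad\int_{r/2}^r\|w-\kappa v\|^2\,dt\le Cr^{2\kappa+\delta}.\tag{7.6}$$

The derivative of $r^{-2\kappa}h$ is $r^{-2\kappa}(2\langle v,w-\kappa v\rangle+O(\mathcal R))$. The dyadic integral of its absolute value is $O(r^{\delta/3})$. So for some $h_0\ge0$,
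$$r^{-2\kappa}h=h_0+O(r^{\delta/3}),\qquad r^{-2\kappa}E=\kappa h_0+O(r^{\delta/3}).$$
By (4.6) and Lemma 5, $|v|^2\le C\rho^{2\kappa}(h_0+\rho^{\delta/3})$ on $\operatorname{spt}T$. Since $\operatorname{ord}p=\kappa$, we conclude that
$$h_0>0,\qquad|v|\le C\rho^\kappa.$$

### Step 3: the limit profile

By the first line of (7.5) and by (7.6), the dyadic integral of $P-\kappa^2h$ is at most $Cr^{2\kappa+\delta}$. So there are radii $r_j\to0$ at which
$$P+r^\delta(\dot E+E+H)\le(\kappa^2h_0+o(1))r^{2\kappa}.$$
These radii are good, and $\mathcal R(r_j)=o(r_j^{2\kappa})$.

Let $g^j$ be the corresponding profiles divided by $r_j^\kappa$. Along a subsequence they have the same domains and converge, uniformly and weakly in $H^1$, to a profile $g$. By (7.3), $\|g\|^2=h_0$ and
$$\kappa h_0\le\langle\Lambda g,g\rangle\le\|g\|\,\|g'\|\le\kappa h_0.$$
Thus $\Lambda g=\kappa g$, and the convergence is strong in $H^1$.

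Let $\tilde g$ be any profile obtained by cutting the components of $g$ at finitely many points and rejoining them, keeping the same graph. We claim that
$$\Lambda\tilde g=\kappa\tilde g.\tag{7.7}$$
Use the fillings
$$r_j^{-\kappa}G(sr_j,\cdot)=\begin{cases}s^\kappa g+(2s-1)(g^j-g),&\frac12\le s\le1,\\ 2^{-\kappa}(2s)^\Lambda\tilde g,&0\le s\le\frac12.\end{cases}$$
In the limit, (4.10) and (7.2) give
$$\kappa h_0\le(1-4^{-\kappa})\kappa h_0+4^{-\kappa}\langle\Lambda\tilde g,\tilde g\rangle.$$
Since $\|\tilde g\|^2=h_0$ and $\|\tilde g'\|^2=\kappa^2h_0$, equality holds in the Cauchy–Schwarz inequality. This proves (7.7). In particular, rejoining can never create a corner.

Whenever the graph of a loop meets that of an arc, even at an endpoint, splice the loop into the arc. After finitely many steps we may assume that **the loops of $g$ are disjoint from its arcs**.

By (7.7), each arc has the form $g_i=b_i\sin\kappa\theta$. We claim that $b_i\sin\pi\kappa=0$. If $\Theta_i=\pi$, this is the endpoint condition. If $\Theta_i\ge3\pi$, consider
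$$g_i(\theta+2\pi)-g_i(\theta)=2b_i\sin(\pi\kappa)\cos\kappa(\theta+\pi).$$
Since $\kappa>1$, the cosine vanishes at some $\theta_0\in(0,\pi)$. Cutting out $[\theta_0,\theta_0+2\pi]$ as a loop creates a corner unless $b_i\sin\pi\kappa=0$.

So either every $b_i$ is zero, or $\kappa$ is an integer at least $2$. In the latter case all arcs pass through $(\pi/\kappa,0)$, and exchanging their tails there shows that the $b_i$ are equal. Since $h_0>0$, we obtain:
$$\text{if $g$ has no loops, then }\kappa\in\mathbb N\text{ and }g_i=b\sin\kappa\theta\text{ for all }i,\text{ with }b\ne0.\tag{7.8}$$

### Step 4: convergence at all scales

For $\phi(\theta,y)\in C^1_c$, put $m_\phi(r)=T_r(\phi(\theta,v/r^\kappa)d\theta)$. The form $d\theta$ vanishes along $\Gamma$, and
$$d\big(\phi(\theta,v/\rho^\kappa)d\theta\big)=\rho^{-\kappa}\partial_y\phi\cdot(dv-\kappa v\,d\rho/\rho)\wedge d\theta.$$
Stokes' theorem, (4.7) and (4.3) give
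$$|\dot m_\phi|\le C\|\phi\|_{C^1}\Big(r^{-\kappa}\int|w-\kappa v|\,d\sigma+r^{-\kappa-1}(\dot E+H)\Big).$$
By Step 2, the dyadic integral of the expression in parentheses is $O(r^{\delta/2}+r^{\kappa-1})=O(r^{\delta/2})$. By (4.9), $m_\phi(r_j)\to\int\phi(\theta,g)\,d\theta$. Hence $m_\phi(r)$ converges to this limit at rate $r^{\delta/2}$.

Now integrate over radii, and use $dA(\vec T)=1+O(\rho+|\vec T-\vec S|^2)$. For every $\Phi\in C^1_c((\mathbb C\setminus\{0\})\times\mathbb R^n)$ we get
$$r^{-2}\int\Phi\Big(\frac zr,\frac v{r^\kappa}\Big)\,d\|T\|=\int_0^\infty\!\!\int\Phi(se^{i\theta},s^\kappa g(\theta))\,d\theta\,s\,ds+O(r^{\delta/2}).\tag{7.9}$$

### Step 5: there are no thin necks

We claim that **the distance from $(\theta,v/\rho^\kappa)$ to the graph of $g$ tends to zero as $X\to0$ in $\operatorname{spt}T$.** This plays the role of the height bound of Krummel–Wickramasekera [KW]. In dimension two it follows from the power rate in (7.9).

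Let $Z$ be the set of all points $(se^{i\theta},s^\kappa g_i(\theta))$ with $s>0$. If the claim fails, there are $X_j\to0$ in $\operatorname{spt}T$ such that, with $r=\rho(X_j)$,
$$(z/r,v/r^\kappa)(X_j)\to(z_*,y_*)\notin Z.$$
The fibre of $Z$ over $z_*$ is finite. So we can choose a linear function $\ell$ on $\mathbb R^n$ and $\tau\in(0,\frac14)$ such that, over the disc $B=\{|z-z_*|\le2\tau\}$, the values of $\ell$ on $Z$ avoid
$$I=[\ell(y_*)-2\tau,\ \ell(y_*)+2\tau].$$
If $B$ meets the real axis, then $0\notin I$, because arcs vanish at their ends.

Choose a smooth convex function $f$ with $f''$ supported in $I$ and equal to $1$ on the middle half of $I$. If $0\notin I$, arrange that $f=0$ on the component of $\mathbb R\setminus I$ containing $0$. Choose a smooth $\varphi\ge0$, supported in the interior of $B$ and equal to $1$ on $\{|z-z_*|\le\tau\}$.

Put $u=\ell(v)/r^\kappa$ and $\varphi_r=\varphi(z/r)$. The field $\varphi_rD(f(u))-f(u)D\varphi_r$ vanishes on $\Gamma$. Stationarity gives
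$$\int\varphi_rf''(u)|\nabla^Tu|^2=\int f(u)\operatorname{tr}_TD^2\varphi_r-\int\varphi_rf'(u)\operatorname{tr}_TD^2u.\tag{7.10}$$

Since $v$ vanishes on the minimal surface $S_p$, we have $\operatorname{tr}_TD^2v=O(|v|+|\vec T-\vec S|)$. By Step 2, the last integral in (7.10) is $O(r)$. Also
$$\operatorname{tr}_TD^2\varphi_r=r^{-2}\big[(\Delta\varphi)(z/r)+O(r+|\vec T-\vec S|)\big].$$
By (7.9), the first integral on the right of (7.10) is, up to $O(r^{\delta/2})$, the integral of $f(\ell(y))\Delta\varphi\,dA$ over the sheets of $Z$.

Each sheet contributes zero. A full sheet over $B$ is a harmonic graph, and $f$ is affine on the range of $\ell$ along it. On a sheet that ends at the real axis, $f(\ell(y))$ vanishes identically. Thus (7.10) is $O(r^{\delta/2})$.

Define
$$\psi=\big(\tau-\max\{|z/r-z_*|,\ |u-\ell(y_*)|\}\big)_+ .$$
Its support avoids $\Gamma$, and has mass $O(r^{2+\delta/2})$ by (7.9). Hence $\int|\nabla^T\psi|^2\le Cr^{\delta/2}$.

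For $0\le s<s'$, apply the Michael–Simon inequality [Si, §18] to $\min\{(\psi-s)_+,s'-s\}$. It gives
$$(s'-s)^2\,\|T\|(\{\psi>s'\})\le C\Big(\int_{\psi>s}|\nabla^T\psi|\Big)^2\le Cr^{\delta/2}\,\|T\|(\{\psi>s\}).$$
Iterating over $l$ equally spaced levels gives $\|T\|(\{\psi>\tau/2\})\le C_lr^{l\delta/2}$ for every fixed $l$.

But this set contains a ball about $X_j$ of radius comparable to $r^\kappa$, disjoint from $\Gamma$. By monotonicity its mass is at least a constant times $r^{2\kappa}$. Taking $l>4\kappa/\delta$ gives a contradiction, and the claim follows.

### Step 6: conclusion

*Proof of Proposition 11.* Suppose first that $g$ has a loop. The graphs of the loops and of the arcs form disjoint compact sets. By Step 5, the punctured support of $T$ near $0$ is the union of two corresponding disjoint, relatively closed sets.

Let $T_1$ be the part of $T$ that follows the loops. Its support avoids $\Gamma\setminus\{0\}$, so near $0$ its boundary is supported at $0$ and therefore vanishes. By (7.9), $0\in\operatorname{spt}T_1$. Thus $T$ splits.

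Suppose now that $g$ has no loops. By (7.8), $\kappa$ is an integer and $Z$ lies in the graph of $b\operatorname{Im}z^\kappa$. Put $\tilde p=p+\kappa b\,z^{\kappa-1}$. By Lemma 4, on $\operatorname{spt}T$,
$$\operatorname{dist}(X,S_{\tilde p})\le|v-b\operatorname{Im}z^\kappa|+C\rho^{\kappa+1}.$$
Apply (7.9) to a cutoff of $|y-b\operatorname{Im}z^\kappa|^2$. This gives
$$\int_{r/4<\rho<4r}\operatorname{dist}(X,S_{\tilde p})^2\,d\|T\|\le Cr^{2\kappa+2+\delta/2}.$$
Lemma 5 for $\tilde p$ yields $\operatorname{ord}\tilde p\ge\kappa+\delta/4$. ∎

*Proof of Proposition 3.* Suppose $T$ does not split. By Proposition 11, every finite order of a polynomial is an integer and is exceeded by the order of another polynomial. So the hypothesis of Proposition 10 holds, and $\operatorname{spt}T\subset S_{p_\infty}$ near $0$. ∎

This completes the proofs of Theorems 1 and 2.
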